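\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Adaptive and Deterministic Dynamic Spanners\\ in Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives the first fully dynamic algorithms that maintain a sparse spanner of sublogarithmic stretch in polylogarithmic update time against an adaptive adversary. Earlier algorithms with such stretch either required the updates to be fixed in advance or had superpolylogarithmic update time. For an $n$-vertex graph, we prove two results:
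\begin{itemize}
\item A randomized algorithm maintains a spanner with stretch $O(k\log\log n)$ and $\Ot(n^{1+1/k})$ edges against an adaptive adversary, in $\poly(\log n)$ amortized update time, for every $k\le\log n$. This is the static trade-off up to a $\log\log n$ factor in the stretch and polylogarithmic factors in the size.
\item A deterministic algorithm maintains a spanner with constant stretch and $O(n^{1+\eps})$ edges in $O(\log^4 n)$ worst-case update time, for every constant $\eps>0$.
\end{itemize}
\end{abstract}

\section{Introduction}
A spanner is a sparse subgraph that approximately preserves distances. If a graph changes by a sequence of updates fixed in advance, a spanner with near-optimal size and stretch can be maintained in polylogarithmic time per update \cite{BKS12,FG19}. Ghaffari and Koo \cite{GK25} recently extended this to parallel batches of updates. These algorithms cluster the vertices around random centers, and the spanner reveals the centers. A user who reacts to the spanner, such as another algorithm that deletes the edges it has used, voids their analysis. Removing this restriction while keeping the speed is a central open problem on dynamic spanners \cite{BBG22,BSS22,CP25}. We solve it up to a $\log\log n$ factor in the stretch, and we give a deterministic solution with constant stretch. We first describe the model and earlier work, and then state the results.

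\subsection{Context: Problems and the Model}
\paragraph{Problem Definitions---Spanners} A subgraph $H$ of an unweighted undirected graph $G=(V,E)$ is a spanner with \emph{stretch} $D$ if $dist_H(u,v)\le D\cdot dist_G(u,v)$ for all $u,v\in V$. It is enough to check this for the edges $uv\in E$. Every $n$-vertex graph has a spanner with stretch $2k-1$ and $O(n^{1+1/k})$ edges \cite{ADD93}, which is optimal under the girth conjecture of Erd\H{o}s.

\paragraph{Dynamic Algorithms and Adversaries} The graph starts with $n$ vertices and no edges. Each update inserts or deletes one edge, and the algorithm then lists the changes to $H$. An \emph{oblivious} adversary fixes all updates beforehand. An \emph{adaptive} adversary chooses each update after seeing all earlier outputs, but it does not see the private coins or the running time. A deterministic algorithm works even if the adversary sees its whole state.

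\subsection{State of the Art and Related Work}
\paragraph{Oblivious Adversaries} Stretch $2k-1$ with $\Ot(n^{1+1/k})$ edges can be maintained in polylogarithmic amortized time \cite{BKS12,FG19}, in $2^{O(k)}\log^3 n$ worst-case time \cite{BFH21}, and in batches with polylogarithmic depth and amortized work per edge \cite{GK25}.

\paragraph{Adaptive Adversaries---Polylogarithmic Time} Bernstein et al.~\cite{BBG22} maintain $\Ot(n)$ edges with $\poly(\log n)$ stretch in polylogarithmic amortized time. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} made this bound worst-case. Both algorithms are randomized. They rest on expander decompositions, and expanders can have logarithmic diameter, so the method does not reach smaller stretch. For spectral sparsifiers, the gap between the two adversaries was closed very recently \cite{PYZ26}.

\paragraph{Adaptive Adversaries---Small Stretch} Ausiello et al.~\cite{AFI06} obtain stretch $3$ and $5$ with update time proportional to the maximum degree. Bhattacharya, Saranurak and Sukprasert \cite{BSS22} obtain stretch $3$ in $\Ot(\sqrt n)$ time. They also obtain stretch $2k-1$ with $O(\log n)$ amortized changes to $H$, but in polynomial time, and they leave the gap in update time open. The closest work to ours is the deterministic algorithm of Chuzhoy and Parter \cite{CP25}. For $512\le k\le(\log n)^{1/49}$ and $1/k\le\delta\le1/400$, it maintains $n^{1+O(1/k)}$ edges with stretch $\poly(k)\cdot2^{O(1/\delta^6)}$ in $n^{O(\delta)}$ worst-case time.

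To our knowledge, no earlier adaptive algorithm has polylogarithmic update time and stretch $o(\log n)$, even with $n^{1.99}$ edges.

\subsection{Our Results}
The two results below have independent proofs, given in Sections~\ref{sec:rand} and~\ref{sec:det}.

\paragraph{(A) Near-Optimal Spanners Against an Adaptive Adversary} The first result covers the whole trade-off. The exponents of its logarithmic factors do not depend on $k$.

\begin{theorem}[\textbf{Adaptive Dynamic Spanners}]\label{thm:rand}
For every integer $1\le k\le\log n$, a randomized data structure maintains a subgraph $H$ of a fully dynamic $n$-vertex graph $G$ with the following guarantees:
\begin{itemize}
\item $H$ is a spanner of $G$ with stretch $O(k\log\log n)$ and $\Ot(n^{1+1/k})$ edges.
\item Each update takes $\poly(\log n)$ amortized time, including the time to list the changes to $H$.
\end{itemize}
The guarantees hold with high probability over any polynomially long sequence of updates chosen by an adaptive adversary.
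\end{theorem}

The algorithm partitions the edges into overlapping pieces. In each piece it keeps a random sample of the edges, in which most vertices form a core of small diameter, and it attaches the other vertices to the core by short paths. When this fails, it finds a poorly expanding set and moves the edges of that set to a smaller piece. The main difficulty is to watch the diameter of the core without revealing anything that the adversary could attack. We use private estimates only to \emph{simulate exactly} a random process that does not depend on them.

The ball growing follows Seymour \cite{Sey95}, and splitting clusters with duplicated boundaries is familiar from decremental neighborhood covers \cite{Chu21}. We also use Cohen's size estimator \cite{Coh97}, selection by exponential weights \cite{MT07}, and Occam-type union bounds \cite{BEHW87}. Rejection sampling was used to hide the randomness of a dynamic estimator by van den Brand et al.~\cite{BGJ22}.

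\paragraph{(B) Deterministic Spanners of Constant Stretch} For constant $k$, the second result removes the randomness, the amortization and the $\log\log n$ factor.

\begin{theorem}[\textbf{Deterministic Dynamic Spanners}]\label{thm:det}
For every integer $k\ge1$, a deterministic data structure maintains a subgraph $H$ of a fully dynamic $n$-vertex graph $G$ with the following guarantees:
\begin{itemize}
\item $H$ is a spanner of $G$ with stretch $2^{O(k^2)}$ and $2^{O(k^2)}\cdot n^{1+1/k}$ edges.
\item Each update takes $2^{O(k^2)}\log^4 n$ worst-case time, including the time to list the changes to $H$.
\end{itemize}
\end{theorem}

For comparison, the fastest setting of \cite{CP25}, $\delta=1/k$, has stretch $2^{O(k^6)}$ and update time $n^{O(1/k)}$. Their slower settings have a better dependence on $k$ in the stretch than Theorem~\ref{thm:det}.

The key ingredient is a near-linear-time procedure that finds cliques whose edges are large bundles of short, edge-disjoint walks. Such a clique withstands many deletions, so it can be contracted to one node. The procedure joins walks whose endpoints agree in more and more digits, in the manner of \cite{BKW03,Wag02}. One round of such bucketing appears in the $3$-spanners of \cite{GP17,BSS22}, and splitting off pairs of edges is the standard route to clique immersions \cite{DDF14}. As in \cite{MPS25}, we spread the pruning over time.

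Both theorems extend to edge lengths in $[1,\Lambda]$ by handling each range $[2^i,2^{i+1})$ separately. This doubles the stretch and multiplies the size by $O(\log 2\Lambda)$. Both algorithms are sequential, and we make no claim about parallel depth. We also do not reach stretch exactly $2k-1$, which remains open in polylogarithmic time.

\section{Preliminaries}
Logarithms are in base $2$, $n$ exceeds a large constant, and $\Ot$ hides factors $\poly(\log n)$. With high probability (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. The letter $C$ denotes a constant that is large in terms of $c$. Dictionaries are balanced search trees.

\paragraph{Even--Shiloach Trees} Consider a graph with $\nu$ vertices and $M$ edges under edge deletions, a set of sources, and a depth $R$. The distances from the source set up to $R$ can be maintained deterministically in $O((M+\nu)R)$ total time \cite{ES81}.

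\paragraph{Concentration} We use the Chernoff bounds, which also hold for sampling without replacement, and the following adaptive form.

\begin{fact}\label{fact}
Let $X_1,X_2,\ldots\in[0,1]$ be adapted to a filtration, and let $\bar X_i$ be the expectation of $X_i$ given the past. With probability at least $1-e^{-y}$, all $h$ satisfy $\sum_{i\le h}\bar X_i\le2\sum_{i\le h}X_i+2y$.
\end{fact}
\begin{proof}
Given the past, $e^{-X_i}$ has expectation at most $1-(1-1/e)\bar X_i\le e^{-\bar X_i/2}$. So $\exp(\sum_{i\le h}(\bar X_i/2-X_i))$ is a nonnegative supermartingale, and it ever exceeds $e^y$ with probability at most $e^{-y}$.
\end{proof}

\section{Spanners Against an Adaptive Adversary}\label{sec:rand}
This section proves Theorem~\ref{thm:rand}. Set
\[
\alpha=1/k,\qquad R=\lceil(k+1)\ln(10\log n)\rceil .
\]
Since $\ln(1+\alpha)\ge1/(k+1)$, we have $(1+\alpha)^R\ge10\log n$. The stretch will be $4R$.

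\subsection{Maintaining a Low-Diameter Core}
To \emph{carve} a nonempty vertex set $S$ from a graph $F$ is to report the pair $(S,S')$, where $S'$ consists of $S$ and its current neighbors, and then to remove $S$ from $F$.

\begin{lemma}\label{lem:carve}
Let $F$ have at most $\nu\le n$ vertices and at most $M$ edges, where $\nu\le M\le n^2$. Suppose that $F$ undergoes edge deletions, which may depend on the pairs reported so far. A randomized data structure carves a possibly empty sequence of sets after the initialization and after each deletion, so that w.h.p.:
\begin{itemize}
\item[(a)] every reported pair satisfies $|S'|^{1+\alpha}\le(0.8\nu)^\alpha|S|$, and hence $|S'|\le0.8\nu$;
\item[(b)] after each operation, any two remaining vertices are at distance at most $2R$ in $F$;
\item[(c)] the total time is $\Ot(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B(u,r)$ be the ball of radius $r$ around $u$ in the current graph. For a remaining vertex $u$ and $0\le r<R$, define
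\[
\tau(u,r)=\left(\frac{|B(u,r)|}{|B(u,r+1)|}\right)^{k}\cdot\frac{\nu}{|B(u,r+1)|}.
\]

\paragraph{An Ideal Process} Let $\lambda=\lceil C\log n\rceil$. The \emph{options} are the pairs $(u,r)$, with weight $w(u,r)=\lceil\tau(u,r)^\lambda\rceil$, and the option \textsc{Stop}, with weight $\lceil1.5^\lambda\rceil$. In each round, the ideal process draws an option with probability proportional to its weight. If it draws $(u,r)$, it carves $B(u,r)$ and starts another round. If it draws \textsc{Stop}, it waits for the next deletion. There are at most $\nu+M+1$ rounds overall.

A round draws a pair with $\tau<1.25$ with probability at most $2nR\cdot1.2^{-\lambda}$. It stops while some pair has $\tau>1.8$ with probability at most $2\cdot1.2^{-\lambda}$. So w.h.p.\ neither ever happens. The inequality $\tau(u,r)\ge1.25$ is exactly (a).

For (b), fix a remaining vertex $u$ at a stop, and put $x_r=\nu/(1.8|B(u,r)|)$. Then $\tau(u,r)\le1.8$ reads $x_{r+1}\le x_r^{1/(1+\alpha)}$. As $x_0\le n$, we get $x_R\le n^{1/(10\log n)}=2^{0.1}$. Thus $|B(u,R)|>\nu/2$, and any two such balls intersect.

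\paragraph{Private Estimates} Let $\eps=1/(10k\lambda)$. For each $1\le j\le\lceil\log\nu\rceil+2$, choose $\Theta(\eps^{-2}\log n)$ independent source sets, each containing every vertex independently with probability $2^{-j}$. Maintain an Even--Shiloach tree of depth $R$ from each set. This gives, for every $u$ and $r\le R$, the fraction $f_j$ of the sets of rate $2^{-j}$ that miss $B(u,r)$.

A fixed ball of size $z$ is missed with probability $(1-2^{-j})^z$, which lies in $[0.5,0.78]$ when $2z\le2^j<4z$. We take the least $j$ with $f_j\in[0.4,0.9]$ and estimate $z$ by $\ln f_j/\ln(1-2^{-j})$, rounded to $O(\log n)$ bits. In a graph that is independent of the source sets, w.h.p.\ every $f_j$ is within $\eps/100$ of its mean. All estimates are then within a factor $1\pm\eps$, and we call them \emph{accurate}.

Let $\hat w$ be the weights computed from the estimates, with the weight of \textsc{Stop} unchanged. If the estimates are accurate, then $w/2\le\hat w\le2w$, by the choice of $\eps$. We keep the weights $\hat w$ in a tree of partial sums. All numbers have polylogarithmically many bits, and a change of one distance label affects $O(R)$ weights. So this takes $\Ot(M)$ total time.

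\paragraph{Exact Simulation} To run a round, propose an option with probability proportional to $\hat w$. Compute its true weight $w$ by breadth-first search, and accept it with probability $\min\{1,w/(2\hat w)\}$. Repeat until a proposal is accepted. With accurate estimates, every proposal is accepted with probability at least $1/4$, and the accepted option has probability exactly proportional to $w$.

This holds conditioned on the source sets and on all earlier outcomes. The adversary sees only the accepted options. Hence the real and ideal processes can be coupled to agree until the first time that the estimates are inaccurate. In the ideal process, the whole sequence of graphs is independent of the source sets. So w.h.p.\ that time never comes, and (a) and (b) hold for the real process.

Give the proposal $(u,r)$ a cost equal to one plus the number of edges incident to $B(u,r)$, and give \textsc{Stop} cost one. The time for a proposal is $\Ot(1)$ times its cost. If $(u,r)$ is accepted, all of these edges leave $F$. So the accepted proposals have total cost $O(M)$, and each proposal costs at most $M+1$. Apply Fact~\ref{fact} with $X_i$ equal to the cost divided by $M+1$ if proposal $i$ is accepted, and to $0$ otherwise, counting the proposal itself as part of the past. It shows that all proposals together cost $O(M\log n)$ w.h.p. This proves (c).
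\end{proof}

\subsection{Decremental Spanners}
Our decremental structure may \emph{drop} an edge, that is, remove it from its graph and report it. Dropped edges are reinserted in Section~\ref{sec:fully}.

\begin{lemma}\label{lem:decr}
Given a graph with $n$ vertices and $m$ edges under adaptive deletions, a randomized data structure maintains a spanner of the edges that are neither deleted nor dropped. W.h.p.:
\begin{itemize}
\item the spanner has stretch $4R$ and $\Ot(n^{1+\alpha})$ edges;
\item at most $m/(10\log n)$ edges are ever dropped;
\item the total time, including the initialization, is $\Ot(m)$.
\end{itemize}
\end{lemma}

Set
\[
\zeta=\alpha/50,\qquad g=\lceil\zeta^{-1}\ln n\rceil+1,\qquad \eta=1/(60g\log n).
\]
The edges are partitioned into \emph{pieces}, whose vertex sets may overlap. The first piece is the whole graph. A piece may hand some of its edges to new pieces, its \emph{children}. Children without edges are not created. The spanner is the union of the spanners of the pieces.

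Consider a piece $P$ created with a set $V_P$ of $\nu$ vertices and with $m_P$ edges. Put $M=\lceil C\eta^{-1}\nu^{1+\alpha}\log n\rceil$. The piece keeps a set $Z\subseteq V_P$ of vertices that have been split off, initially empty. All its edges lie within $U=V_P\setminus Z$.

\paragraph{Phases} The piece runs in phases. If it has at most $M$ edges at the start of a phase, it becomes \emph{sparse}: from then on it keeps all its edges in the spanner and only processes deletions.

Otherwise it samples a uniformly random set of $M$ of its edges, and runs Lemma~\ref{lem:carve} with parameter $\nu$ on the graph $F$ that they form on $U$. Let $(S_1,S_1'),(S_2,S_2'),\ldots$ be the pairs reported in this phase, and let $W=\bigcup_jS_j$. As soon as the adversary has deleted more than $\eta M$ sampled edges from $P$, a new phase starts.

\paragraph{Levels and Parents} Each $v\in U$ has a level $\ell(v)$. It is $0$ at the start of a phase, becomes $1$ when $v$ is carved, and never decreases within the phase. An edge of $P$ is \emph{eligible} for $v$ if it joins $v$ to a vertex of lower level. Each $v\in U\cap W$ keeps one eligible edge as its \emph{parent edge}, and loses it as soon as the edge is deleted or stops being eligible. The spanner of $P$ consists of the current edges of $F$ and the parent edges. Write $L_i=\{v\in U:\ell(v)\ge i\}$.

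\paragraph{The Update Procedure} At the start of a phase and after each deletion in it, we first let Lemma~\ref{lem:carve} finish carving. If now $|W|\ge\nu/10$, we call \textsc{Dissolve}. Otherwise we repeat the following while some $v\in U\cap W$ has no parent edge.
\begin{enumerate}
\item Draw $\lceil C\eta^{-1}\log n\rceil$ independent uniform edges of $P$ at $v$, or none if $v$ is isolated.
\item If a drawn edge is eligible, the first such edge becomes the parent edge. We call this a \emph{choice}.
\item Otherwise increase $\ell(v)$ by one. If it reaches $R+1$, call \textsc{Split}. If then $|Z|\ge\zeta\nu$, call \textsc{Retire}.
\end{enumerate}
The three operations are as follows. The last two end the piece.
\begin{itemize}
\item \textsc{Split}: Find $1\le i\le R$ with $|L_i|^{1+\alpha}\le\nu^\alpha|L_{i+1}|$. Create a child on $L_i$. Each edge with an endpoint in $L_{i+1}$ goes to this child if both its endpoints are in $L_i$, and is dropped otherwise. Move $L_{i+1}$ from $U$ to $Z$.
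\item \textsc{Retire}: Give all remaining edges to one child on $U$.
\item \textsc{Dissolve}: Create a child on each $S_j'$ and one on $U\setminus W$. Edges with no endpoint in $W$ go to the last child. For any other edge, take the least $j$ such that $S_j$ contains an endpoint. The edge goes to the child on $S'_j$ if both its endpoints are in $S'_j$, and is dropped otherwise.
\end{itemize}

The index required by \textsc{Split} exists. Otherwise the numbers $y_i=\nu/|L_i|$ would satisfy $y_1>10$ and $y_{i+1}>y_i^{1+\alpha}$ for all $i\le R$. This gives $y_{R+1}>n$, although $L_{R+1}\ne\emptyset$. Note also that a split removes only edges incident to $W$, so it does not affect $F$. If it removes the parent edge of $v$, it removes $v$ too, because $v$ is the endpoint of higher level.

In the analysis we assume the guarantees of Lemma~\ref{lem:carve} in all phases. The rest of the algorithm sees only the reported pairs, so it counts as part of the adversary in that lemma.

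\begin{lemma}\label{lem:potential}
The pieces form at most $g$ generations. In each generation, $\sum_Pm_P\le m$ and $\sum_P|V_P|^{1+\alpha}\le n^{1+\alpha}$.
\end{lemma}
\begin{proof}
A child has at most $\nu/10$ vertices if it comes from \textsc{Split}, at most $(1-\zeta)\nu$ if it comes from \textsc{Retire}, and at most $0.9\nu$ if it comes from \textsc{Dissolve}. This bounds the number of generations. Each edge goes to at most one child, which gives the first sum.

For the second, we show that the values $|V_{P'}|^{1+\alpha}$ of the children $P'$ of $P$ add up to at most $\nu^{1+\alpha}$. The children from splits contribute at most $\nu^\alpha|Z|$. A child from \textsc{Retire} contributes at most $\nu^\alpha(\nu-|Z|)$, which settles that case. If the piece dissolves, Lemma~\ref{lem:carve}(a) bounds the total by
\[
\nu^\alpha\bigl(|Z|+0.8^\alpha|W|+\nu-|W|\bigr).
\]
This is at most $\nu^{1+\alpha}$, since $(1-0.8^\alpha)|W|\ge0.2\alpha\cdot\nu/10=\zeta\nu>|Z|$.
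\end{proof}

\begin{lemma}\label{lem:drop}
W.h.p., a piece drops at most $6\eta m_P$ edges.
\end{lemma}
\begin{proof}
The draws in Step 1 are fresh. So w.h.p., whenever Step 3 is reached, at most an $\eta$ fraction of the edges at $v$ are eligible. An edge dropped by \textsc{Split} joins some $v\in L_{i+1}$ to a vertex of level below $i$. It was therefore eligible when $v$ rose from level $i$ to level $i+1$. Thus $v$ accounts for at most $\eta$ times its initial degree in $P$. A vertex is split off only once, so all splits together drop at most $2\eta m_P$ edges.

For \textsc{Dissolve}, call a sequence of pairs of sets $\emptyset\ne S_j\subseteq S'_j\subseteq V_P$ a \emph{pattern} if $\sum_j|S_j'|\le\nu^{1+\alpha}$. The reported pairs form a pattern, by Lemma~\ref{lem:carve}(a). An edge \emph{violates} a pattern if it has an endpoint in some $S_j$ and, for the least such $j$, it is not contained in $S'_j$. A pattern can be written as a list of at most $\nu^{1+\alpha}$ vertices with two flag bits each. So there are at most $(4\nu+1)^{\nu^{1+\alpha}}$ patterns.

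Suppose that a fixed pattern is violated by more than a $4\eta$ fraction of the edges present at the start of the phase. Then it is violated by more than $\eta M$ sampled edges, except with probability $e^{-\eta M}$. By the choice of $M$, w.h.p.\ this implication holds for all patterns at once.

Now take the reported pattern and a sampled edge that violates it at index $j$. Neither endpoint was carved before $S_j$. Had the edge still been in $F$ at that time, $S'_j$ would contain it. So the adversary deleted it from $P$ during the phase. At most $\eta M$ sampled edges were deleted, and hence \textsc{Dissolve} drops at most $4\eta m_P$ edges.
\end{proof}

The adversary sees the parent edges and can try to push their lower endpoints upward. The next lemma shows that this gains little, because the history of the levels has a short description.

\begin{lemma}\label{lem:choices}
W.h.p., a phase with $D$ deletions makes $O(D+\nu R\log n)$ choices.
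\end{lemma}
\begin{proof}
A vertex never chooses the same edge twice at the same level, so a phase makes at most $n^4$ choices. A \emph{schedule} assigns a value $\sigma(w,i)\in\{0,\ldots,n^4,\infty\}$ to each $w\in V_P$ and $1\le i\le R$. There are $\exp(O(\nu R\log n))$ schedules. In the \emph{true} schedule, $\sigma(w,i)$ is the number of choices made before $w$ reaches level $i$, or $\infty$ if it never does.

Fix any schedule $\sigma$. Consider a choice by a vertex $v$ of level $i$ with $q$ eligible edges. Order these edges $vw$ by increasing $\sigma(w,i)$, breaking ties in a fixed way. Call the choice \emph{late} if it takes one of the last $\lceil q/2\rceil$. Given the past, and given that a choice is made, the chosen edge is uniform among the eligible ones. So the choice is late with probability at least $1/2$. By Fact~\ref{fact} and a union bound, w.h.p.\ for all schedules at once, the number of choices is at most four times the number of late choices plus $O(\nu R\log n)$.

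We count the late choices under the true schedule. At most $D$ of them pick an edge that is then deleted. At most $\nu R$ are the last choice of their vertex at its level. In every other case, $v$ loses the edge $vw$ because $w$ reaches level $i$, and $v$ then chooses again at level $i$. By that time, all edges that precede $vw$ in the order have stopped being eligible too. So fewer than $q/2$ eligible edges remain. For fixed $v$ and $i$ the eligible set only shrinks, so this case occurs at most $\log n$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decr}]
Consider an edge of a piece that is not sparse. After an update, each endpoint reaches level $0$ along at most $R$ parent edges. The vertices of level $0$ are those remaining in $F$, and they are within distance $2R$ of each other. So the stretch is at most $4R$.

A piece contributes at most $M+\nu=\Ot(\nu^{1+\alpha})$ edges, so Lemma~\ref{lem:potential} gives the size bound. By Lemmas~\ref{lem:potential} and~\ref{lem:drop}, at most $6\eta gm=m/(10\log n)$ edges are dropped.

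For the time, store edge lists as arrays, so that sampling is fast. Store also the vertices of each level, and the parent edges entering each vertex. A phase has $O(\nu R)$ level increases. A parent edge is inspected $O(R)$ times, once for each increase at its lower endpoint. By Lemmas~\ref{lem:carve} and~\ref{lem:choices}, a phase with $D$ deletions thus takes $\Ot(M+D)$ time, apart from creating children.

Every phase after the first is paid for by the $\eta M$ deletions that preceded it, and the first takes a sample only if $M<m_P$. Creating a child takes time near-linear in its size and in the number of edges dropped. By Lemma~\ref{lem:potential}, the total is $\Ot(m+n^{1+\alpha})$. Finally, either $m\ge n^{1+\alpha}$, or the first piece is sparse from the start and only stores its $m$ edges. In both cases the time is $\Ot(m)$.
\end{proof}

\subsection{Fully-Dynamic Spanners}\label{sec:fully}
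We use the logarithmic method of Bentley and Saxe \cite{BS80}, as \cite{BKS12,GK25} do, and account for the dropped edges.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Every $n^2$ updates, we restart and insert the current edges again. This costs $O(1)$ amortized insertions per update, and leaves at most $2n^2$ \emph{real} insertions between restarts.

The edges are partitioned among instances $I_0,I_1,\ldots$ of Lemma~\ref{lem:decr}, and $H$ is the union of their spanners. A deletion goes to the instance that holds the edge. Dropped edges are queued, and are inserted again one by one before the update ends. We number all insertions, real or not. At insertion number $h$, let $2^i$ be the largest power of two dividing $h$. We build $I_i$, with fresh randomness, from the new edge and the edges of $I_0,\ldots,I_{i-1}$, and we empty those instances. The new instance has at most $2^i$ edges.

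As long as $h\le4n^2$, the instances built in the first $h$ insertions have total size at most $h(\log h+1)\le5h\log n$. Over their whole lives they drop at most $h/2$ edges. By induction on $h$, after $t$ real insertions we have $h\le2t\le4n^2$. The total time is therefore $\Ot(t)$, plus a dictionary lookup per deletion.

At most $O(\log n)$ instances exist at a time, and after each update every edge of $G$ lies in one of them. So $H$ has stretch $4R=O(k\log\log n)$ and $\Ot(n^{1+1/k})$ edges. A union bound over the polynomially many high-probability events completes the proof.
\end{proof}

\section{Dynamic Contractions, and Deterministic Spanners}\label{sec:det}
This section proves Theorem~\ref{thm:det}. Set
\[
K=64k,\qquad b=\lceil(2n)^{1/K}\rceil,\qquad s=b^8 .
\]
Then $b^{32}=O(n^{1/(2k)})$. If $b<8^K$, then $n=2^{O(k^2)}$ and $H=G$ meets the size bound. So we assume $b\ge8^K$.

\subsection{The Contraction Procedure}
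The input is a bipartite multigraph between at most $n$ \emph{tails} and at most $p\le n$ \emph{nodes}. We call its edges \emph{arcs}, and let $M$ be their number. We assume that
\begin{equation}\label{eq:hyp}
M\ge nb^{32}/2,\quad\text{and at most $2M/(nb^{32})$ arcs join any tail to any node.}
\end{equation}
Put $d=\lceil M/p\rceil$ and $\mu=\lfloor d/b^{14}\rfloor$. Then
\[
M\le pd\le2M,\qquad d\ge b^{31},\qquad d/(2b^{14})\le\mu\le d/b^{14}.
\]
Split the nodes into at most $2p$ \emph{copies} of degree at most $d$. Give the copies distinct labels of $K$ digits in base $b$.

A \emph{bundle} is a set of $\mu$ walks between the same two distinct copies. A \emph{thick clique} is a set of $s$ copies together with one bundle for each pair of them.

\begin{lemma}\label{lem:contract}
Under \eqref{eq:hyp}, a deterministic algorithm finds in $O(M\log n)$ time a family of thick cliques such that:
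\begin{itemize}
\item all their walks are arc-disjoint, and each has at most $4^K$ arcs;
\item there are at least $M/4^K$ walks in total;
\item there are at most $2pb^{14}$ bundles and at most $p/b$ cliques.
\end{itemize}
\end{lemma}

\begin{proof}
We first gather walks into bundles, taking care that no pair of copies gets too many. We then assemble cliques greedily. The greedy step spends $\poly(b)$ time per bundle, which the $\mu$ walks of the bundle pay for. Walks are concatenated by pointers and written out at the end.

\paragraph{Step 1: Forming Bundles} There are rounds $j=0,\ldots,K-1$. A $0$-walk is a single arc. For $j\ge1$, a $j$-walk has $2^j$ arcs and joins two distinct copies that agree in their first $j$ digits. The \emph{pivots} are the tails in round $0$, and the copies in later rounds.

A round $j\ge1$ begins by setting aside, for each pair of copies, as many bundles of $j$-walks as possible. So in every round, at most $\mu$ of the remaining $j$-walks have the same two endpoints. For round $0$ this follows from \eqref{eq:hyp}.

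In round $j$, call a pair of copies \emph{saturated} once it is joined by at least $b^3\mu$ new $(j+1)$-walks. All walks are arc-disjoint, so a copy is in at most $d/(b^3\mu)\le2b^{11}$ saturated pairs. We maintain a coloring of the copies with $3b^{11}$ colors in which no saturated pair is monochromatic.

Process the pivots one at a time. At pivot $x$, group the remaining $j$-walks ending at $x$ into \emph{classes}, by the color and the $(j+1)$-st digit of their other endpoint. While some class has two walks whose other endpoints differ, join them at $x$ into a $(j+1)$-walk. When $x$ is done, add the newly saturated pairs one by one, recoloring one endpoint greedily if necessary. After the last pivot, discard the remaining $j$-walks.

A pair gains walks at a pivot only if it was unsaturated before that pivot, and it gains at most $\mu$. So it receives fewer than $(b^3+1)\mu$ walks in a round. Hence it has at most $Kb^3\le b^4$ bundles overall.

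When a pivot is done, each of its at most $3b^{12}$ classes has a single other endpoint. So round $0$ discards at most $n\cdot3b^{12}\cdot2M/(nb^{32})\le M/4$ arcs. The later rounds discard at most
\[
\sum_{j<K}2^j\cdot2p\cdot3b^{12}\mu\ \le\ 12\cdot2^KM/b^2\ \le\ M/4
\]
arcs. There are no $K$-walks, since labels are distinct. So the bundles contain at least $M/2$ arcs, in walks of at most $2^{K-1}$ arcs. Their number $\beta$ satisfies
\[
\frac{pb^{14}}{2^{K+1}}\le\frac{M}{2^K\mu}\le\beta\le\frac M\mu\le2pb^{14}.
\]
There are $O(M)$ walks over all rounds, and sorting them into classes takes $O(M\log n)$ time. A recoloring takes $O(b^{11})$ time, which we charge to the $b^3\mu$ walks of the newly saturated pair.

\paragraph{Step 2: Forming Cliques} Let $J_0$ be the multigraph on the copies whose edges are these $\beta$ bundles. For $j=0,\ldots,K-1$ we build a \emph{simple} graph $J_{j+1}$, initially empty, as follows. Take each copy $x$ and each digit value $a$ in turn. While $x$ has $s$ distinct neighbors in $J_j$ with $(j+1)$-st digit $a$, pick $s$ such neighbors and do one of two things.
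\begin{itemize}
\item If two of them, $u$ and $u'$, are not adjacent in $J_{j+1}$, remove one edge $xu$ and one edge $xu'$ from $J_j$. Concatenate their walks in pairs, and add the resulting bundle to $J_{j+1}$ as the edge $uu'$.
\item Otherwise, remove the $\binom s2$ edges among them from $J_{j+1}$, and output them as a thick clique.
\end{itemize}

An edge of $J_j$ is made of $2^j$ original bundles, and its endpoints agree in their first $j$ digits. So $J_K$ stays empty, and every output bundle is made of at most $2^{K-1}$ original ones. This bounds the length of the walks by $4^K$.

Edge multiplicities are at most $b^4$, so at most $2p\cdot b\cdot s\cdot b^4=2pb^{13}$ edges are left behind in $J_j$. Over all $j$, these contain at most $2^{K+1}pb^{13}\le\beta/2$ original bundles, because $b\ge8^K$. So the cliques have at least $\beta/2^K$ bundles, and hence at least $\beta\mu/2^K\ge M/4^K$ walks. They have at most $\beta$ bundles, so there are at most $4\beta/s^2\le8p/b^2\le p/b$ cliques.

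Each iteration decreases the total number of edges in the graphs $J_j$, so there are at most $\beta$ iterations. Each takes $O(s^2\log n+\mu)$ time. The total is $O(pb^{30}\log n+M)=O(M\log n)$.
\end{proof}

\subsection{Nested Contractions for Decremental Spanners}
The structure below may \emph{release} an edge, meaning that it no longer promises a short path for it. Unlike a dropped edge, a released edge stays in the graph and may still be used in the spanner.

\begin{lemma}\label{lem:detdecr}
There is a value $\gamma=2^{O(k^2)}\log n$ for which the following holds. Given a multigraph with $n$ vertices and $m\le\poly(n)$ edges under deletions, a deterministic data structure maintains a subgraph $H$ such that:
\begin{itemize}
\item $H$ has $O(\gamma nb^{32})$ edges, and it joins the endpoints of every present, unreleased edge by a path of length at most $4^{K^2}$;
\item the initialization takes $O(\gamma m)$ time and releases no edge;
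\item a deletion takes $O(\gamma)$ worst-case time and releases at most $\gamma$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
We first build a \emph{tower} that handles a $4^{-K^2}$ fraction of the edges.

\paragraph{Layers} Orient the edges arbitrarily, so that each is an arc with a tail and a head in $V$. Layer $i$ consists of a set $A_i$ of arcs, each assigned to one of $p_i$ nodes. We view it as a bipartite multigraph between tails and nodes. In layer $0$, all arcs are present, $p_0=n$, and the node of an arc is its head.

A \emph{bucket} is the set of all arcs with a given tail and node. It is \emph{large} if it has at least $|A_i|/(nb^{32})$ arcs, so at most $nb^{32}$ buckets are large. If the large buckets contain at least half of $A_i$, then layer $i$ is the last, and we say that the tower \emph{covers} the arcs in those buckets.

Otherwise, let $M>|A_i|/2$ be the number of arcs in the other buckets. Some nonempty bucket is not large, so $|A_i|>nb^{32}$. These $M$ arcs therefore satisfy \eqref{eq:hyp}, and we apply Lemma~\ref{lem:contract} to them. The nodes of layer $i+1$ are the thick cliques. Its arcs are the first and last arcs of their walks, each assigned to the clique of its walk.

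We have $1\le p_{i+1}\le p_i/b$ and $|A_{i+1}|\ge|A_i|/4^K$. As $n<b^K$, there are at most $K$ layers, and the tower covers at least $m/4^{K^2}$ edges. It is built in $O(Km\log n)$ time. There is no additive term $n$, since Lemma~\ref{lem:contract} is applied only when $M\ge n$.

\paragraph{Deletions} Initially all arcs are \emph{live} in all their layers. Deleting an edge kills it in layer $0$. A walk computed in layer $i$ \emph{dies} when the first of its arcs is killed in layer $i$.

For a thick clique $Q$ of layer $i$ and a copy $u$ in $Q$, the \emph{port} $(Q,u)$ is the set of the $(s-1)\mu$ arcs by which walks of $Q$ end at $u$. When a walk of $Q$ between $u$ and $u'$ dies, we kill its two end arcs in layer $i+1$. We also kill, in layer $i+1$, three more live arcs in each of the ports $(Q,u)$ and $(Q,u')$, or all of them if fewer remain. This maintains two invariants.

\paragraph{Invariant 1} An arc that is live in layer $i+1$ is live in layer $i$.

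\paragraph{Invariant 2} If the port $(Q,u)$ has an arc that is live in layer $i+1$, then fewer than $(s-1)\mu/3$ walks of $Q$ at $u$ have died. In particular, fewer than $(s-1)/3$ bundles of $Q$ at $u$ have lost all their walks.

\medskip
A covered edge is released if it is killed in the last layer without being deleted. The walks of a layer are arc-disjoint, so a kill in layer $i$ causes at most $8$ kills in layer $i+1$. A deletion thus causes at most $8^K$ kills in total.

\paragraph{The Subgraph} The tower puts into $H$ one surviving walk from each bundle that has one, in every layer. It also puts in one live arc from each large bucket of the last layer that has one. This amounts to at most $nb^{32}+\sum_i2p_ib^{14}4^K=O(nb^{32})$ edges. With linked lists for bundles, ports and buckets, a kill takes $O(4^K)$ time.

We claim that two live arcs of layer $i$ with the same node have heads at distance at most $D_i$ in $H$, where $D_0=0$ and $D_{i+1}=2\cdot4^K(D_i+1)$. This is clear for layer $0$. Take two live arcs of layer $i+1$, in ports $(Q,u)$ and $(Q,u')$. By Invariant 1 they are live in layer $i$. If $u=u'$, they share a node in layer $i$ and we are done.

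Otherwise, since $2(s-1)/3<s-2$, Invariant 2 gives a third copy $w$ in $Q$ such that the bundles $uw$ and $wu'$ both have a walk in $H$. Follow these two walks. They have at most $2\cdot4^K$ arcs, all live in layer $i$. Where consecutive arcs share a tail, they meet in $H$. Where they share a node, their heads are at distance at most $D_i$. The same bound connects the two given arcs to the two ends of the route. There are at most $4^K+1$ such connections, which proves the claim.

It follows that $D_i+1\le4^{(K+1)i}\le4^{K^2}$ for $i<K$. A covered arc that is live in the last layer shares its tail and its node with the arc that represents its bucket in $H$. So its endpoints are at distance at most $4^{K^2}$.

\paragraph{Covering All Edges} Build another tower on the uncovered edges, and repeat until every edge is covered. This gives $O(4^{K^2}\log n)$ towers, whose inputs have total size at most $4^{K^2}m$. Each edge keeps pointers to its occurrences in the towers, and a deletion is processed in all of them. The stated bounds follow.
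\end{proof}

\subsection{Fully-Dynamic Spanners with Worst-Case Update Time}
We rebuild in the background, following Overmars and van Leeuwen \cite{OvL81}, and treat released edges as insertions. The rebuilding is scheduled by the number of real updates, so releases cannot trigger further work within the same update.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Call the $t$-th update \emph{step} $t$. An edge that is deleted and later inserted again counts as a new edge. Let $X_t$ consist of the edge inserted in step $t$, if there is one, and of all edges released by any instance during step $t$. Let $L=\lceil\log n^2\rceil$.

For each $0\le i\le L$ and each positive multiple $T$ of $2^i$, we run an instance $I(i,T)$ of Lemma~\ref{lem:detdecr}. For $i<L$, its input is the union of the sets $X_t$ with $T-2^i<t\le T$. For $i=L$, its input consists of the edges of $G$ found by scanning all vertex pairs. Edges already deleted at the time they are read are skipped. The instance lives for seven blocks of $2^i$ steps after step $T$.
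\begin{itemize}
\item In block 1, it reads its input, initializes, and registers the edges of its subgraph. This work is spread evenly over the block.
\item In block 2, it replays the deletions of steps $T+1,\ldots,T+2\cdot2^i$, at a rate of two steps per step.
\item In blocks 3 to 6, it processes deletions as they occur.
\item In block 7, it gradually unregisters its edges and is discarded.
\end{itemize}
Changes to its subgraph in blocks 2 to 6 are registered at once. The instance is up to date after each step $t$ with $T+2\cdot2^i\le t\le T+6\cdot2^i$. After step $t$, the spanner $H$ consists of the present edges that are registered by some instance or lie in $X_{t-2}\cup X_{t-1}\cup X_t$. We maintain it with a dictionary of counters.

\paragraph{Stretch} Let $e$ be present after step $t$, and let $t'\le t$ be the last step with $e\in X_{t'}$. If $t-t'\le2$, then $e\in H$. If $3\cdot2^i\le t-t'<6\cdot2^i$ for some $i<L$, let $T$ be the least multiple of $2^i$ with $T\ge t'$. Otherwise $t-t'\ge3\cdot2^L$, and we take $i=L$ and the largest multiple $T$ of $2^L$ with $T\le t-2\cdot2^L$.

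In both cases $T\ge t'$, the instance $I(i,T)$ is up to date, and $e$ is in its input. It has not released $e$, since that would have happened after step $T$, contradicting the choice of $t'$. So $H$ joins the endpoints of $e$ by a path of length at most $4^{K^2}=2^{O(k^2)}$.

\paragraph{Time and Size} At most $7(L+1)$ instances exist in any step, and each processes at most two deletions. So
\[
|X_t|\le B:=1+14(L+1)\gamma .
\]
The input of $I(i,T)$ has at most $B2^i$ edges, including for $i=L$. Each instance therefore spends $O(\gamma B)$ time per step. The update time is $O(L\gamma B)=2^{O(k^2)}\log^4n$.

The size of $H$ is $O(L\gamma nb^{32}+B)=2^{O(k^2)}n^{1+1/(2k)}\log^2n$. Since $\log^2n=O(k^2n^{1/(2k)})$, this is $2^{O(k^2)}n^{1+1/k}$.
\end{proof}

\end{document}
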